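\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}} \def\P{{\mathbb P}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\R{{\mathbb R}} \def\DD{{\mathbb D}}
\def\cd{{\cal D}} \def\ce{{\cal E}} \def\cf{{\cal F}}
\def\cl{{\cal L}} \def\cp{{\cal P}} \def\cz{{\cal Z}}
\def\ep{\varepsilon} \def\tht{\vartheta}
\def\pr#1#2{\langle #1,#2\rangle}
\def\dev{\mathop{\rm dev}\nolimits}
\newcommand{\para}[1]{\medbreak\noindent{\bf #1}\enspace}
\newenvironment{stat}[1]{\para{#1}\sl}{\par\medbreak}
\newenvironment{pf}{\noindent{\sl Proof\/}.\enspace}{\hfill$\square$\par\medbreak}

\title{\bf Dual complexes of maximal\\ log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent The dual complex of a log Calabi--Yau pair is conjectured to be a
finite quotient of a sphere. We prove this, up to homeomorphism, in every
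dimension for pairs with maximal intersection and standard coefficients.
For simple normal crossings pairs the complex is a sphere.
\end{abstract}

\section*{Introduction}
Every component of a Type III degeneration of $K3$-surfaces meets the other
components in a cycle of rational curves. Because of this the dual graph of the
central fibre is a triangulated surface; see \cite{St} for degenerations
realising Platonic triangulations. In higher dimension the components of a
maximal Calabi--Yau degeneration are log Calabi--Yau pairs, and the cycle is
replaced by the dual complex of such a pair. A folklore conjecture says that
this complex is the quotient of a sphere by a finite orthogonal group. It was
formulated by Koll\'ar and Xu \cite[Question~4]{KX} and is also called the
algebro-geometric Poincar\'e conjecture \cite{MM}.

In this paper I prove the conjecture, up to homeomorphism, in all dimensions for
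pairs with maximal intersection and standard coefficients. This includes all
pairs occurring in maximal degenerations. For a simple normal crossings pair the
dual complex is a sphere. It follows that the dual complex of a maximal
degeneration is locally of the form $\R^n/G$, and that it is a manifold if the
model is semistable, as in Kulikov's theorem. I do not obtain piecewise linear
homeomorphisms, and I do not treat other coefficients or non-maximal
intersection. Nor do I decide whether the dual complex of a maximal degeneration
of strict Calabi--Yau manifolds is globally a sphere \cite[Question~7]{KX}.

Koll\'ar and Xu determine the rational homology of the complex and bound its
fundamental group, which is finite by \cite{Br}. This settles dimension at most
four, and dimension five for normal crossings pairs. Pairs with a suitable Mori
fibration or with small birational complexity are studied in \cite{Ma,MM}.
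In general two difficulties remained: torsion in the homology, and singular
points of the complex which no cover of the variety explains.

My method is to construct a geometric structure. The cone over the dual complex
has a linear structure, singular in codimension two. Counting discs gives walls
in this cone, labelled by series with non-negative coefficients. At a positive
point of the mirror these series become probability distributions. By the law of
large numbers a broken line with large slope then follows a geodesic of a new
connection. If the positive point is chosen by a minimum principle, the
connection has bounded holonomy and develops the cone onto $\R^n/G$.

Walls and theta functions come from \cite{GHK,GHKK,GS}. Counting
non-archimedean discs with toric tails, with deformation invariance, glueing
and wall-crossing, is due to Keel, White and Yu \cite{KY,KWY}. They assume the
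interior to be smooth. I need singular interiors and an exponential bound, and
therefore give independent proofs. The minimum principle is suggested by the
conifold point \cite{Ga}, and the developing map by Thurston's identification of
measured laminations with a cotangent space of Teichm\"uller space \cite{Th}.

The first section states the results and fixes a good model. Section 2
illustrates the method with the pentagon. Curves are counted in Section 3, and
Section 4 derives the theta functions. The positive point is found in Section 5.
The last section constructs the flat structure and proves the theorems.

\section{Log Calabi--Yau pairs}

\para{(1.1)}
A {\sl log Calabi--Yau pair\/} $(X,D)$ is a complex projective log canonical pair
with $K_X+D\sim_\Q0$. We put $n=\dim X$. The {\sl dual complex\/} $\cd(X,D)$ is
that of the reduced part of the boundary on a dlt modification. It is invariant
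under crepant birational maps \cite{dFKX}. The cone over it is the space of
quasi-monomial valuations of log discrepancy zero. The pair has {\sl maximal
intersection\/} if $\dim\cd(X,D)=n-1$. The {\sl standard\/} coefficients are $1$
and $1-1/k$. We write snc for simple normal crossings.

\begin{stat}{(1.2) Theorem.}
Let $(X,D)$ be a log Calabi--Yau pair with maximal intersection and standard
coefficients. Then $\cd(X,D)$ is homeomorphic to $S^{n-1}/G$ for a finite group
$G\subset O(n)$.
\end{stat}

\begin{stat}{(1.3) Theorem.}
If moreover $X$ is smooth and $D$ is a reduced snc divisor, then $\cd(X,D)$ is
homeomorphic to $S^{n-1}$.
\end{stat}

\begin{stat}{(1.4) Corollary.}
Let ${\cal X}\to S\ni0$ be a projective degeneration of relative dimension $n$,
with $K_{\cal X}\sim_\Q0$ and $({\cal X},X_0)$ dlt. Suppose that the dual complex
of $X_0$ has dimension $n$. Then it is covered by open sets homeomorphic to
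quotients $\R^n/G$. If the degeneration is semistable, it is a topological
manifold.
\end{stat}

\para{(1.5)}
Up to and including (6.4) we assume that $n\geq2$, that the intersection is
maximal, that $D$ is reduced, and that there is an $n$-form $\Omega$ with divisor
$-D$. For a dlt pair of this kind we use the following facts \cite[Ch.~4]{Ko}.
Each stratum, with its induced boundary, is again such a pair. A one-dimensional
stratum is a rational curve containing two point strata. Any two point strata in
a given stratum are joined by a chain of such curves inside it. The non-snc locus
meets each component of $D$ in codimension at least two. If the components are
$\Q$-Cartier, the pair is snc along the one-dimensional strata
\cite[Thm.~4.5]{NXY}.

By \cite[Thm.~49]{KX}, see also \cite[Thm.~4.2]{FS}, a $\Q$-factorial dlt pair of
this kind is crepant birational to a pair $(\bar X,\bar D)$ in which $\bar D$ is
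the support of an effective ample divisor. Moreover, the affine variety
$U=\bar X\setminus\bar D$ is identified with an open subset of $X\setminus D$.

\begin{stat}{(1.6) Lemma.}
The variety $U$ has a dlt compactification $(X,D)$, crepant birational to
$(\bar X,\bar D)$, with the following properties. The components $D_j$ are
$\Q$-Cartier. The divisor $D$ is the support of an effective ample Cartier
divisor $A_0$. The dual complex is simplicial, and its vertices can be coloured
with $n$ colours such that adjacent vertices have different colours.
\end{stat}

\begin{pf}
Take a log resolution with a relatively ample exceptional divisor \cite{KW} and
blow up all strata of its total boundary, in order of increasing dimension. On
the resulting variety $Y$ let $D_Y$ be the sum of the divisors of log discrepancy
zero and $E$ the sum of the other exceptional divisors. The dual complex of $D_Y$
is a subcomplex of a barycentric subdivision, so it is simplicial and coloured.
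Choose an ample $\R$-divisor $A$, supported on $D_Y+E$, whose coefficients along
$D_Y$ are positive and linearly independent over $\Q$.

The divisor $K_Y+D_Y+\frac12E$ is equivalent to an effective divisor with support
$E$, and $D_Y+\frac12E$ is equivalent to a big klt boundary. So its minimal model
program with scaling of $A$ terminates \cite{BCHM}. It contracts $E$ and is an
isomorphism at the generic points of the strata of $D_Y$. It ends with a dlt pair
$(X_1,D_1)$, with $X_1$ of Fano type, on which the transform of $A$ is nef.

Let $X_1\to X$ be the contraction defined by this divisor. A contracted curve has
degree zero on every component of $D_1$. Hence the components descend to
$\Q$-Cartier divisors, and no contracted curve passes through a point stratum. So
$(X,D)$ is dlt with the same dual complex. Finally, $X\setminus D$ is affine and
has the same regular functions as $U$.
\end{pf}

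We call such an $(X,D)$ a {\sl good model}, and fix one.

\para{(1.7) The skeleton.}
Let $B$ be the cone over the dual complex. It lies in the vector space with basis
$e_j$ and coordinates $y_j$, indexed by the components $D_j$. We write $B(\Z)$
for its integral points. A maximal cone $\sigma$ corresponds to a point stratum,
and a cone $\tau$ of codimension one to a curve $Z_\tau$. Let $\Delta$ be the
union of the smaller cones and put $B_0=B\setminus\Delta$. We declare
$\sum a_jy_j$ to be linear across $\tau$ if $(\sum a_jD_j)\cdot Z_\tau=0$. This
makes $B_0$ an integral linear manifold. A {\sl chart\/} is a convex open cone in
$B_0$, contained in two adjacent maximal cones. Tangent vectors to $\sigma$ are
measured with the maximum norm. The letters $C$ and $c$ denote positive constants
which may change from line to line.

A point is {\sl generic\/} if its coordinates span a $\Q$-vector space of
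dimension $n$, and a {\sl wall point\/} if this dimension is $n-1$. A wall point
lies in $B_0$ and on exactly one rational hyperplane, always called $H$. A line
with rational direction through a generic point consists of generic points and
wall points, and crosses the hyperplanes of the latter transversally.

\para{(1.8) Coordinates.}
Take general sections $s_0,\dots,s_n$ of a high multiple of $A_0$, subject to
$s_i$ vanishing on all components of colour $i$. They have no common zero, so
they define a finite map $x\colon X\to\P^n$. At every point stratum the
$x_i=s_i/s_0$ are local coordinates defining the branches of $D$.

Let $K$ be a complete algebraically closed extension of the trivially valued
field $\C$, with value group $\R_{>0}$. Analytic spaces are Berkovich spaces over
$K$, and {\sl small\/} means of norm less than $1$. The valuations of local
equations of the $D_j$ define a map $\rho\colon U^{\rm an}\to B$. Over the
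interior of a maximal cone, $x$ identifies $U^{\rm an}$ with the part of the
torus where all $|x_i|<1$, and $\rho=-\log|x|$. The composition of $\rho$ with an
analytic curve is piecewise linear with integral slopes. It is balanced over
$B_0$; over $\tau$ this is the degree condition defining the linear structure.

Over a generic point $y$, every non-zero rational function $g$ is a constant
times a monomial in $x$ times $(1+{\rm small})$. Thus $\log|g|=F_g(y)$, where
$F_g$ is continuous and piecewise linear on $B$. Let $\cf$ be the set of positive
multiples of finite maxima of the $F_g$, with $g$ regular on $U$. For an ample
$\Q$-divisor $A=\sum a_jD_j$ put $F_A=\sum a_jy_j$. If the $g_i$ are a basis of
sections of a very ample multiple $NA$, then
$$NF_A\circ\rho=\max\log|g_i|$$
on all of $U^{\rm an}$. In particular $F_A\in\cf$. We put $F=F_{A_0}$. This
function has a positive kink across each $\tau$. The integer $\pr{dF(y)}m$ is the
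{\sl level\/} of the integral tangent vector $m$ at $y$. We fix a rational $c_0>0$
such that all $A_0\pm c_0D_j$ are ample and effective.

\section{The pentagon}

\para{(2.1)}
This example is not used in the proofs. Let $X$ be the Del Pezzo surface of
degree five and $D$ a pentagon of lines. Then $B$ consists of five cones, with
$$e_{i-1}+e_{i+1}=e_i\;.$$
This is the relation in a regular hexagon, so the linear structure has cone angle
$5\pi/3$.

The other five lines put the wall function $\psi=1+\chi^{-e_i}$ on the $i$th ray.
The theta functions satisfy $\tht_{i-1}\tht_{i+1}=1+\tht_i$, see \cite{GHK}. The
symmetric positive solution is the golden ratio $\gamma$. There $\chi^{-e_i}$ has
the value $\gamma^{-1}$ and $\psi$ the value $\gamma$. So $\psi$ defines a
probability distribution on the exponents $0$ and $-e_i$, with mean
$a=-\gamma^{-2}e_i$. Correcting the linear structure by this mean gives
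$$e_{i-1}+e_{i+1}=e_i+a=\gamma^{-1}e_i=2\cos(2\pi/5)\,e_i\;.$$
Now the five cones close up to the plane of a regular pentagon. In general the
walls are dense, and we have to show that the corrections converge.

\section{Curves with tails}

\para{(3.1)}
Let $\Sigma$ be the complement of some disjoint open discs in $\P^1$, possibly
with one marked point, the {\sl puncture}. Its {\sl spine\/} is the tree joining
the boundary circles and the puncture. The complement of the spine consists of
open discs, the {\sl twigs}. Let $f\colon\Sigma\to X$ be an analytic map meeting
$D$ at most in the puncture. A twig is {\sl trivial\/} if $\rho\circ f$ is
constant on it.

\begin{stat}{(3.2) Lemma.}
Twigs attached over a generic point are trivial. The initial slope $v$ of a
non-trivial twig attached over a wall point lies in $H$ and satisfies
$\pr{dF_A}v<0$ for all ample $A$ supported on $D$.
\end{stat}

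\begin{pf}
Call an edge of $\rho\circ f$ generic if it has non-zero slope and passes through
a generic point. It ends in a generic point, or in a wall point whose hyperplane
it meets transversally. By balancing it is continued by another generic edge. The
tree is finite, so a twig contains no generic edge. Hence $v=0$ at a generic
point and $v\in H$ at a wall point.

The function $\max\log|g_i\circ f|$ of (1.8) does not increase as we go into the
twig. If its initial slope is zero, some $g_i\circ f$ has constant and maximal
norm on the twig. Then all points of the twig have the same specialisation in
$X$. Local equations of multiples of the $D_j$ at that point are units on the
twig, and so have constant norm. The twig is trivial.
\end{pf}

A leg of the spine which starts along a rational line through a generic point is
therefore a broken line. It bends only at wall points, and crosses their
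hyperplanes transversally. The slope before a bend is the slope after it plus an
element of the pointed cone
$$\Gamma_H=\{v\in H\mid\pr{dF}v+c_0|v|\leq0\}\;.$$
This element is non-zero if a non-trivial twig is attached.

\para{(3.3) Definition.}
As {\sl ends\/} we take $\infty$, called the {\sl root}, the point $0$, and
possibly the point $1$. Put $\zeta=z$ at $\infty$ and $0$, and $\zeta=z-1$ at
$1$. At most one end, not the root, is a puncture, labelled by a point
$p\in B(\Z)$. Every other end is a {\sl tail}. It is labelled by a maximal cone
$\sigma$, a slope $m\in\Z^n$, and a disc around the end with boundary
$|\zeta|=r$. Let $\Sigma$ be the complement of the open tail discs.

A {\sl tailed curve\/} is a map $h\colon\P^1\to\P^n$ with an analytic lift
$f\colon\Sigma\to X$, so $x\circ f=h$, such that:
\begin{itemize}
\item[(i)] $f$ maps into the snc locus and meets $D$ at most in the puncture,
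where it has intersection multiplicity $p_j$ with $D_j$;
\item[(ii)] on each closed tail disc $h=b\zeta^m(1+{\rm small})$, with
$b\in(K^*)^n$ and the small term vanishing at the end, and $\rho\circ f$ maps the
boundary circle into the interior of $\sigma$.
\end{itemize}
We prescribe the constant $b=u$ at the root, and assume that $y=-\log|u|\in\R^n$
is generic. The root circle lies over $y-m\log r$. The $m$ are the slopes of the
spine, oriented away from the root. The lift $f$ is determined by $h$.

\begin{stat}{(3.4) Proposition.}
Fix the ends, cones, slopes and $p$. There is a Galois stable set of at most
$C^{1+|p|+\sum|m|}$ maps $h$ over the algebraic closure of $\C(u)$, independent
of $y$ and the radii, which contains all tailed curves.
\end{stat}

\begin{pf}
Glue $f^*T_X(-\log D)$ to trivial bundles on the tail discs, using the frame
$x_i\partial/\partial x_i$. This gives a bundle $\ce$ on $\P^1$. On the boundary
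circles $\Omega$ is $\bigwedge d\log x_i$ times a constant times
$(1+{\rm small})$. So $\det\ce$ is trivial, and $\Omega$ has constant norm on a
generator, on all of $\Sigma$.

The degree $d$ of $h$ is the number of zeroes of $s_0\circ f$ on $\Sigma$ plus
the poles at the tail ends. The first number is determined by the slopes at the
ends. Therefore $d\leq C(|p|+\sum|m|)$. Write $h=(h_0:\dots:h_n)$ with binary
forms $h_i$. Let $\beta$ be a form vanishing on the branch locus of $x$ and on
the coordinate hyperplanes. As $y$ is generic, $\beta(h)\neq0$. Let $\cz$ be the
locus of maps of degree $d$ for which the $h_i$ have the given orders at the tail
ends, and $\beta(h)$ has the given multiplicities at the ends and the given list
of multiplicities elsewhere.

Along an analytic arc in $\cz$ through $h$ the roots of $\beta(h)$ do not
collide. The normalised pull-backs of $x$ then form a family of covers with
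constant branching. So the sheet $f$ persists, and with it (i) and (ii). The
lowest non-zero derivative along the arc is a section of $\ce$.

The Zariski closure over $\C$ of the point $h\in\cz$ is smooth at $h$ and
dominates the torus with coordinates $u$. Hence the sections of $\ce$ span its
fibre at $\infty$, and $\ce$ is trivial. No non-zero section vanishes at
$\infty$, so $h$ is isolated in the part of $\cz$ with given $u$.

It remains to count such isolated points. Put $N=d\deg\beta$. There are at most
$C^N$ patterns of multiplicities. The closure of the set of forms of degree $N$
with $d_e$ roots of multiplicity $e$ is an image of $\prod\P^{d_e}$. Its degree
is at most
$$\frac{(\sum d_e)!}{\prod d_e!}\prod e^{d_e}\leq4^N\;.$$
The graph of $h\mapsto\beta(h)$ has degree at most $(\deg\beta)^{N+1}$, and the
remaining conditions are linear. The bound follows from B\'ezout's inequality.
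\end{pf}

\begin{stat}{(3.5) Corollary.}
For fixed discrete data the number of tailed curves depends only on $y$ and the
radii. The slopes of the spines are bounded, and all non-trivial twigs are
attached over a fixed finite union of rational hyperplanes.
\end{stat}

\begin{pf}
The first statement follows from Galois stability, and the slopes are bounded in
terms of $\deg h$. A non-trivial twig attached over the interior of a maximal
cone contains a zero of some $h_i$. The coordinates of the point of attachment
are then integral combinations of valuations of finitely many elements, algebraic
over $\C(u)$. By Newton polygons this point is the image of $y$ under one of
finitely many rational linear maps. It is not generic, so that map is singular.
\end{pf}

\para{(3.6) Tubes.}
Let $\DD$ be the open unit polydisc, with coordinates $t=(t_1,\dots,t_n)$. A {\sl
tube\/} over $\Sigma$ is an analytic map $\Phi\colon\Sigma\times\DD\to X$ with
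three properties. Each $\Phi(\,\cdot\,,t)$ satisfies (i). The
$\partial\Phi/\partial t_i$ form a frame of $\Phi^*T_X(-\log D)$. Each boundary
circle lies over the interior of a maximal cone, and there
$$x\circ\Phi=b\zeta^m(1+t)^M\bigl(1+e(\zeta,t)\bigr)\;,\qquad M\in GL_n(\Q)\;,$$
where all Taylor coefficients of $e$ have norm at most some $\theta<1$. The {\sl
sections\/} of a tube are the maps $z\mapsto\Phi(z,s(z))$ with
$s\colon\Sigma\to\DD$. On a tail disc we use the {\sl toric tube\/}
$b\zeta^m(1+t)$. Two tubes {\sl match\/} on a circle if they have the same cone
and slope there, and their constants $b$ agree up to $1+{\rm small}$.

A circle on a leg of the spine is {\sl clean\/} for $f$ if it lies over the
interior of a maximal cone and $h=b\zeta^m(1+{\rm small})$ on it. Circles over
generic points are clean, by (3.2).

\begin{stat}{(3.7) Lemma.}
{\rm(a)} Every tailed curve is a section of a tube, which restricts to a tube on
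each piece cut off by clean circles.

{\rm(b)} Two tubes with a common section have the same sections.

{\rm(c)} Let $\P^1$ be cut by disjoint circles into tail discs and other pieces,
carrying matching tubes. Then there is a unique compatible system of sections
with given value at $\infty$. It is a tailed curve.
\end{stat}

\begin{pf}
(a) As $y$ is generic, the completed algebraic closure $L$ of $\C(u)$ consists of
the convergent series $\sum c_qu^q$, with $q\in\Q^n$ and $c_q\in\C$. By (3.4) the
curve is defined over $L$. Define $\Phi$ by substituting $u^q(1+t)^q$ for $u^q$
in its coefficients. For each $t$ this is an isometric embedding of $L$, so
$\Phi(\,\cdot\,,t)$ is a tailed curve. The $\partial\Phi/\partial t_i$ are
sections of the trivial bundle $\ce$ spanning the fibre at $\infty$, so they form
a frame. Each element of $L^*$ is a monomial times $1+{\rm small}$. This gives
the required form on a clean circle, with a rational matrix $M$. The value of
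$\Omega$ on the frame has constant norm, and $M=1$ at the root. Hence $M$ is
invertible on every clean circle.

(b) We may assume that the common section is $t=0$ for both tubes. By the frame
condition there is a unique formal series $\Xi(z,t)$, without constant term and
with coefficients analytic on $\Sigma$, such that $\Phi(z,\Xi)=\Phi'(z,t)$. On
the boundary circles its coefficients have norm at most $1$. By the maximum
principle the same holds on $\Sigma$. So $\Xi$ maps $\Sigma\times\DD$ to $\DD$,
and sections of $\Phi'$ are sections of $\Phi$.

(c) Use the coordinates $\log(1+t)$. The pieces form a tree, so we can absorb the
matrices $M$ by rational linear changes, which are isometries. The condition on
each circle then says that the difference of two sections equals a small function
which depends $\theta$-Lipschitz on them. The linear problem has a unique
solution, without loss of norm, by the Mittag-Leffler decomposition. The
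contraction principle gives the result. The glued map $h$ is algebraic by GAGA.
\end{pf}

\begin{stat}{(3.8) Proposition.}
Cut $\Sigma$ along a circle on a leg. Tailed curves for which this circle is
clean, with given cone and slope, correspond bijectively to pairs $(f_1,f_2)$ of
tailed curves on the two pieces. Here $f_1$ has the given root and a new tail at
the circle. The root of $f_2$ has the cone, the slope and the constant $b$ of
this tail, and $-\log|b|$ is generic.
\end{stat}

\begin{pf}
Genericity holds because $M$ is invertible. Given $f$, restrict its tube to the
two pieces and complete each with a toric tube. By (c) we find first $f_1$ and
then $f_2$. Given $(f_1,f_2)$, glue their tubes and apply (c). By (b) and the
uniqueness in (c) these constructions are inverse to each other.
\end{pf}

\begin{stat}{(3.9) Proposition.}
Let $y$ and the radii vary in a connected open set. Suppose that, locally
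uniformly for generic $y$, the boundary circles of all tailed curves keep a
positive distance from the non-trivial twigs, and their images keep a positive
distance from the boundaries of the cones. Then the number of tailed curves is
the same for all parameters with $y$ generic.
\end{stat}

\begin{pf}
Let $L_0$ be a finite Galois extension of $\C(u)$ over which the maps $h$ of
(3.4) and the components of the normalised pull-backs $\Sigma_h\to\P^1$ of $x$
are defined. Conditions (i) and (ii) make sense for every valuation on $L_0$
extending a monomial valuation $y$. Take a convergent sequence of parameters with
generic $y_k$, and extensions $v_k$ of $y_k$. Passing to a subsequence, we may
assume that $v_k\to v$ and that the same maps $h$ are tailed curves for all $k$.
We show that such an $h$ remains a tailed curve for all valuations and radii near
the limit. This suffices: by Galois conjugation, any other sequence with the same
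limit has a subsequence with extensions converging to the same $v$.

By hypothesis the $h_i$ have no zeroes in fixed collars around the boundary
circles. So the lifts $f_k$ extend to a fixed neighbourhood of $\Sigma$. For $g$
regular on $U$ the functions $g\circ f_k$, multiplied by a fixed power of $\zeta$
at the puncture, are uniformly bounded there. An ultralimit of their
Mittag-Leffler coefficients gives a lift of $h$ over a valued extension of
$(L_0,v)$. So at $v$ the part of $\Sigma_h$ above a closed neighbourhood of
$\Sigma$ has a connected component of degree one, which above the root circle is
the prescribed branch of $x^{-1}$.

A decomposition of a compact fibre into open and closed parts spreads to the
nearby fibres. Thus we obtain lifts for all valuations near $v$, and for large
$k$ these are the $f_k$. Only finitely many points on this component of
$\Sigma_h$ map to $D$ or to the non-snc locus, and none lies on our sheet above
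the collars. So it is a locally constant condition that one of them lies on the
sheet. The cones of the boundary circles are locally constant too. Hence (i) and
(ii) hold near the limit, as they hold for the $f_k$.
\end{pf}

\section{Theta functions}

\para{(4.1)}
For generic $y\in\sigma$ let $N_{p,m}(y)$ be the number of tailed discs with
puncture $p$, root cone $\sigma$, root slope $m$ and radius $1$. By rescaling
$z$, discs of any other radius are counted by $N_{p,m}$ at the image of the root
circle, if that is generic. Put
$$\tht_{p,y}=\sum_mN_{p,m}(y)\chi^m\;.$$

\begin{stat}{(4.2) Lemma.}
{\rm(a)} $N_{p,m}(y)\leq C^{1+|p|+|m|}$, and $N_{p,m}$ is constant on the
chambers of a finite set of rational hyperplanes.

{\rm(b)} If $N_{p,m}(y)\neq0$, then $\pr{d\varphi(y)}m\leq\varphi(p)$ for all
$\varphi\in\cf$. In particular
$$\pr{dF(y)}m+c_0|m|\leq2F(p)\;.$$

{\rm(c)} The part of $\tht_{p,y}$ of level $F(p)$ is $\chi^p$ if $p\in\sigma$, and
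zero otherwise.

{\rm(d)} If $r\in\sigma$ is integral, then $N_{p,r}(y+tr)=\delta_{pr}$ at the
generic points with $t\gg0$.

{\rm(e)} If $N_{p,m}(y)\neq0$, then $N_{kp,km}(y)\neq0$ for all $k\geq1$.
\end{stat}

\begin{pf}
Part (a) follows from (3.4), (3.5) and (3.9). Almost all points of the spine are
generic, so on it $\log|g\circ f|=F_g\circ\rho\circ f$. This function is convex,
with final slope $F_g(p)$. This gives (b), where we use the divisors
$A_0\pm c_0D_j$ for the last inequality. If the level of $m$ is $F(p)$, the spine
has no non-trivial twig and does not leave $\sigma$. Then $h=uz^m$ and $m=p$,
which proves (c). In (d) the spine meets none of the hyperplanes of (3.5)
transversally, and the same conclusion holds. For (e) compose with
$z\mapsto z^k$.
\end{pf}

Let $y_0$ be a wall point and $\nu$ a primitive integral equation of $H$. By (a)
the series $\tht_{p,y}$ have coefficientwise limits $\tht_p^\pm$ on the two sides
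$\pm\nu>0$. We write $\tht^\pm_{p,k}$ for the part with $\pr\nu m=k$.

\begin{stat}{(4.3) Theorem.}
There is a series $\psi$ with exponents in $\Gamma_H$ and non-negative integral
coefficients, such that
$$\tht^-_{p,k}=\tht^+_{p,k}\,\psi^k\qquad\hbox{for all $p$ and all $k\in\Z$.}$$
Its constant term is positive, and equals $1$ if $y_0$ is interior to a maximal
cone.
\end{stat}

\begin{pf}
Let $\pr\nu m>0$. Count the short tailed annuli with root slope $m+v$ and second
slope $m$, whose root circle lies on the negative side and whose second circle
lies on the positive side, both near $y_0$. By (3.5) all non-trivial twigs are
attached over $H$. So by (3.9) the number does not depend on the parameters. Take
it as the coefficient of $\chi^v$ in a series $\psi_m$.

The constant term counts annuli without non-trivial twigs. Inside a maximal cone
there is just the monomial one. Let $y_0\in\tau$. The formal neighbourhoods of
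the two affine lines covering $Z_\tau$ are products of a line and a formal
polydisc, with equations of the boundary as coordinates. Up to factors
$1+{\rm small}$, the transition is the monomial one defining the linear
structure. Monomial maps in these coordinates give tubes over the two halves of
the annulus. They match on the circle over $\tau$, and the proof of (3.7)(c)
produces a tailed annulus. So the constant term is positive.

Now count curves with three ends. Let the root slope $m'$ satisfy
$\pr\nu{m'}>0$. Take radius $e^\ep$ at the root and $e^{-\ep}$ at the other
tails, with $|y-y_0|\ll\ep\ll1$. First let the other ends be tails with slopes
$m_1$ and $m_2$ on which $\nu$ is positive. By (3.9) the number does not depend
on $y$. The vertex of the spine lies over $y$, or over its image under a rational
shear fixing $H$. This point is generic and on the same side as $y$.

Cut the three legs close to the vertex and apply (3.8). Pieces not crossing $H$
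are monomial and count once. If $y$ is on the negative side, the two outer legs
cross $H$. Otherwise only the root leg does. Comparing the two counts for all
$m'$ gives
$$\psi_{m_1}\psi_{m_2}=\psi_{m_1+m_2}\;.$$
So $m\mapsto\psi_m$ extends to a homomorphism on the whole lattice. For $m_0\in H$
the series $\psi_m\psi_{m_0}^j$ has non-negative integral coefficients for all
$j\in\Z$. Its constant term shows that $\psi_{m_0}$ has constant term $1$. A
non-constant term of $\psi_{m_0}$ of highest level would give a negative
coefficient for some $j$. Hence $\psi_{m_0}=1$, and $\psi_m=\psi^{\pr\nu m}$.

Finally replace the tail with slope $m_2$ by the puncture $p$. The same
comparison shows that $\chi^{m'}$ has equal coefficients in
$$\chi^{m_1}\psi^{\pr\nu{m_1}}\tht_p^-\qquad\hbox{and}\qquad
\chi^{m_1}\psi^{\pr\nu{m'}}\tht_p^+\;.$$
As $k=\pr\nu{m'-m_1}$ can be any integer, this is the claim.
\end{pf}

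In particular, $N_{p,m}(y+tm)$ does not increase with $t$. Together with (4.2)(c)
this shows that
\begin{equation}\label{straight}
N_{p,p}(y)\geq1\quad\hbox{if $p$ and $y$ lie in a common chart or maximal cone.}
\end{equation}

\begin{stat}{(4.4) Proposition.}
Every product of theta functions is a finite sum $\sum\alpha^r\tht_r$, with
coefficients independent of $y$. For generic $y$ in a maximal cone containing
$r$, the number $\alpha^r$ is the coefficient of $\chi^r$ in the product at
$y+tr$, $t\gg0$. In particular it is a non-negative integer.
\end{stat}

\begin{pf}
By (4.2)(b) products are defined, and have finitely many exponents above any
given level. Let $g$ be a linear combination of products. It satisfies the
formula of (4.3). Consider a term $\chi^m$ whose level is the highest occurring
at any $y$. Its coefficient is constant on the maximal cone $\sigma$ in which it
occurs. If $m$ pointed out of $\sigma$ through a facet, (4.3) and the kink of $F$
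would give a term of higher level in the next cone. So $m\in\sigma$, and the
level is non-negative. The coefficient is unchanged across facets containing $m$.
By (1.5) it is therefore the same in all maximal cones containing $m$. We can
remove it by subtracting a multiple of $\tht_m$. This process ends. The formula
for $\alpha^r$ follows from (4.2)(d).
\end{pf}

\para{(4.5)}
The proof of the main theorem is an induction on the dimension, in which we also
prove the following statement.
\begin{itemize}
\item[$(S_n)$] {\sl On every good model of dimension $n$ there is a generic $y$
such that the exponents of the $\tht_{p,y}$ do not lie in a closed half space.}
\end{itemize}
For $n\geq3$ we assume $(S_{n-1})$ from now on. It is used only in the next
lemma.

\begin{stat}{(4.6) Lemma.}
For every $j$ there are a positive multiple $r$ of $e_j$ and points
$q_1,\dots,q_s\in B(\Z)$, with $q_1$ interior to a maximal cone, such that
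$\sum F(q_i)>F(r)$ and $\tht_{kr}$ occurs in $\tht_{kq_1}\cdots\tht_{kq_s}$ for
all $k\geq1$.
\end{stat}

\begin{pf}
Put $Z=D_j$ and take a good model of it, starting from a small
$\Q$-factorialisation. By $(S_{n-1})$ and (4.2)(e) there are a generic $y'$ and
tailed discs at $y'$ with slopes $m_i$ summing to zero. We can take the first
disc to be monomial, with direction close to $y'$. For $n=2$ we use instead the
maps $uz^{\pm1}$ to $Z=\P^1$.

The tube of such a disc $f$ consists of conjugates of $f$ and is \'etale in $t$.
Therefore, outside the puncture, $f$ misses every subvariety of codimension two
defined over $\C$. For the same reason the order of vanishing at the puncture is
a monomial valuation, of log discrepancy zero, and so is centred on a stratum of
$Z$. The interior of the good model is open in that of the $\Q$-factorialisation.
So $f$ and its tube map to $Z$, into the snc locus of $(X,D)$. As $y'$ is
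generic, the boundary form of the tube holds also in the coordinates $x|_Z$.

Restrict the tube to a closed subpolydisc of radius close to $1$. Its source is
then an affinoid with trivial Picard group. As $(X,D)$ is log smooth along the
image, the tube extends in the normal direction, with an extra small coordinate
$x'$. We can arrange that $Z$ pulls back to $x'=0$ and that the other components
pull back as before. Substitute $x'=\ep z^e(1+t_n)$, with $e$ a large integer,
and glue to a toric tube as in (3.7)(c). Divide the last coordinate by $\ep$. For
$\ep=0$ the equations are triangular: the first $n-1$ are solved by $f$, and the
last is linear in the logarithms. The solution is non-degenerate, so it persists
for small $|\ep|$.

We obtain tailed discs in $X$ at all generic points $y=(y',T)$ with $T\gg0$. They
have punctures $q_i$ and slopes $\tilde m_i$ lifting the $m_i$. For large $e$ the
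sum $r=\sum\tilde m_i$ is a positive multiple of $e_j$. By (4.2)(e) and (4.4),
$\tht_{kr}$ occurs in the product. We have $F(r)\leq\sum F(q_i)$ by (4.2)(b).
Equality would force all $\tilde m_i$ into one maximal cone, by (4.2)(c). This is
impossible, as $\sum m_i=0$ and $m_1\neq0$.
\end{pf}

\section{Positive characters}

\para{(5.1)}
A {\sl positive character\/} is a function $w\colon B(\Z)\to(0,\infty)$ such that
$\tht_p\mapsto w(p)$ is a ring homomorphism. By (\ref{straight}) and (4.4),
$\log w$ is subadditive on each chart and each maximal cone. So
$$\ell_w(p)=\lim_{k\to\infty}\frac1k\log w(kp)\leq\log w(p)$$
exists and is subadditive there. Let $\cp$ be the set of positive characters with
$\ell_w(e_j)>-\infty$ for some $j$.

For a covector $\xi$ at $y$ put
$w_{y,\xi}(p)=\sum_mN_{p,m}(y)e^{\pr\xi m}$. If all these sums converge, then
$w_{y,\xi}\in\cp$. By (4.2) this is so if $\xi$ is a large multiple of $dF(y)$.
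The same construction applies to the series $\tht_p^\pm$.

\begin{stat}{(5.2) Lemma.}
For $w\in\cp$ the number $M=\max_j\ell_w(e_j)/F(e_j)$ is non-negative, and
$-CMF\leq\ell_w\leq MF$. So $\ell_w$ extends to a convex function on each chart.
\end{stat}

\begin{pf}
The upper bound is subadditivity. Apply (4.6) to an index $j$ where the maximum
is attained. Then
$$MF(r)=\ell_w(r)\leq\sum\ell_w(q_i)\leq M\sum F(q_i)\;.$$
Hence $M\geq0$ and $\ell_w(q_1)\geq-CM$. A lower bound at an interior point $q$
of a cone or chart spreads to all its points $p$, by
$\ell_w(p)\geq N\ell_w(q)-\ell_w(Nq-p)$ with $N\approx C|p|$. In finitely many
steps we reach all of $B$.
\end{pf}

\begin{stat}{(5.3) Lemma.}
If $w\in\cp$ and $\xi$ is a subgradient of $\ell_w$ at a generic point $y$, then
$w_{y,\xi}\leq w$.
\end{stat}

\begin{pf}
Fix $q$ and a finite set $I$ of exponents. The $N_{q,m}$ with $m\in I$ are
constant on a convex cone around $y$. For $p$ deep inside it, (4.4) gives
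$$w(p)w(q)\geq\sum_{m\in I}N_{q,m}(y)\,w(p+m)\;.$$
If $p$ has direction close to $y$, we can iterate this
$k=\lfloor\delta|p|\rfloor$ times, with $\delta>0$ fixed. As
$\log w(p')\geq\ell_w(p')\geq\pr\xi{p'}$, we get
$$w(p)\,w(q)^k\geq e^{\pr\xi p}\Bigl(\sum_{m\in I}N_{q,m}(y)e^{\pr\xi m}\Bigr)^k.$$
Let $p$ go to infinity along a rational ray, and then let the ray tend to that of
$y$. Since $\ell_w(y)=\pr\xi y$, the sum is at most $w(q)$.
\end{pf}

\para{(5.4)}
Fix a closed ball $Q\subset\{F<1\}$ in the interior of a maximal cone. For large
$R$ let $\Lambda_R(w)$ be the average of $R^{-1}\log w(p)$ over the integral
points of $RQ$. Let $\Lambda_\infty(w)$ be the average of $\ell_w$ over $Q$. By
subadditivity $\Lambda_R(w)\to\Lambda_\infty(w)$. For $R\leq\infty$ put
$$\cl_R=W+\Lambda_R\;,\qquad W(w)=\sum_pe^{-F(p)^2}w(p)\;.$$
The sum converges, as $w$ grows at most exponentially. By (5.2) we have
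$\Lambda_R\geq-C(1+\log^+W)$. So a sequence on which $\cl_R$ is bounded, even
with varying $R$, satisfies $e^{-CF}\leq w\leq e^{CF}$ and has a subsequence
converging in $\cp$. For finite $R$ the functional therefore has a minimiser. The
case $R=\infty$ is treated in (5.10).

\begin{stat}{(5.5) Proposition.}
Let $w$ minimise some $\cl_R$, $R\leq\infty$, and put $\ell=\ell_w$. Then $\ell$
is differentiable at every generic $y$, and $w=w_{y,\xi}$ for $\xi=d\ell(y)$. At
a wall point $\xi$ has one-sided limits $\xi^\pm$, the series $\tht^\pm_p$ has
the value $w(p)$ at $\xi^\pm$, and
$$\xi^+=\xi^-+\nu\log\psi(\xi)\;.$$
Here $\psi(\xi)$ is finite and depends only on the restriction of $\xi^\pm$ to
$H$.
\end{stat}

\begin{pf}
The functional is strictly monotone in $w$. The function
$\xi\mapsto\cl_R(w_{y,\xi})$ is strictly convex where finite, because $W$
contains the exponentials of a basis. So at most one $\xi$ satisfies
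$w_{y,\xi}\leq w$, and for it equality holds. By (5.3) this proves the first
statement.

By Fatou's lemma the same argument applies to a limit $\xi^\pm$ and the series
$\tht_p^\pm$. By (\ref{straight}) and (4.3) some $\tht^-_p$ dominates
$\chi^p\psi^k$ with $k>0$, so $\psi(\xi^-)$ is finite. By (4.3) the value of
$\tht_p^+$ at $\xi^-+\nu\log\psi(\xi^-)$ is $w(p)$. Uniqueness gives the formula.
\end{pf}

\para{(5.6)}
For a minimiser put
$$\mu_y(p,m)=N_{p,m}(y)\,e^{\pr{\xi(y)}m-\ell(p)}\;.$$
Its total mass $d(p)=w(p)e^{-\ell(p)}$ does not depend on $y$. At a wall point
the terms of $\psi(\xi)$, divided by their sum, define a probability distribution
$\pi$ on $\Gamma_H$. By (4.3) and (5.5), on the slice $\pr\nu m=k$ we have
\begin{equation}\label{conv}
\mu^-=\mu^+*\pi^{*k}\quad(k\geq0)\;,\qquad
\mu^+=\mu^-*\pi^{*|k|}\quad(k\leq0)\;.
\end{equation}
From now on $R\geq1$ is an arbitrary scale, not related to the functional. Put
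$$S^R_y(m)=\sum_{F(p)\leq R}\mu_y(p,m)\;.$$
It is supported where $\pr{dF}m+c_0|m|\leq2R$.

\begin{stat}{(5.7) Lemma.}
$S^R_y(m)\leq1$.
\end{stat}

\begin{pf}
We use descending induction on the level of $m$, and follow the ray $y+tm$. By
convexity of $\ell$, the number $S^R_{y+tm}(m)$ does not decrease with $t$,
except at the finitely many wall points where some $N_{p,m}$ jumps. At these, by
(\ref{conv}), the value before the wall is an average of the value behind it and
of values at vectors of higher level. If the ray leaves its maximal cone
$\sigma$, all vectors in this average have higher level. Otherwise $m\in\sigma$.
By (4.2)(d) the value is then eventually $0$ or $e^{\pr\xi m-\ell(m)}\leq1$.
\end{pf}

The Hessian $D\xi$ of $\ell$ is a positive semi-definite matrix of measures on
$B_0$. Its jump part lives on the rational hyperplanes. Let $\kappa$ be the
remaining, diffuse part. Let $\lambda_H$ be the measure on $H$ such that the
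indicator function of $\{\nu>0\}$ has derivative $\nu\lambda_H$.

\begin{stat}{(5.8) Lemma.}
For $\ep>0$ put $S_\ep(m)=S^R_y(m)e^{\ep\pr{dF}m}$ and $J=\sum_mS_\ep(m)\,m$. At
a wall point define $t\geq0$ by $e^{-t}=\sum_v\pi(v)e^{\ep\pr{dF}v}$. Then $J$ is
a bounded vector field, and on $B_0$
$$\mathop{\rm div}J\geq\sum_mS_\ep(m)\,\kappa(m,m)+
\sum_H\sum_m|\pr\nu m|\bigl(1-e^{-|\pr\nu m|t}\bigr)S^+_\ep(m)\,\lambda_H\;.$$
\end{stat}

\begin{pf}
Boundedness follows from (5.7) and the support. As function of $y$, $S^R_y(m)$ is
a finite step function times $e^{\pr\xi m}$. By the chain rule
\cite[Thm.~3.96]{AFP} the diffuse part of its derivative is
$S^R_y(m)\kappa(m,\,\cdot\,)$. By (\ref{conv}) and (5.7) its jump at a wall point
is at most
$$1-\pi(0)^{|k|}\leq|k|\log\psi(\xi)\leq C|m|\,|\xi^+-\xi^-|\;.$$
So its variation is at most $C|m|\,|D\xi|$, and we may differentiate $J$ term by
term. The diffuse part of the divergence is the first sum.

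Let $G_k^\pm$ be the total mass of $S_\ep^\pm$ on the slice $\pr\nu m=k$. The
jump of $\pr\nu J$ is $\sum k(G_k^+-G_k^-)$. Inside a maximal cone (\ref{conv})
gives $G_k^-=e^{-kt}G_k^+$ for all $k$. On a cone $\tau$ the same holds with $t$
increased by $\ep$ times the kink of $F$. This gives the second sum.
\end{pf}

\begin{stat}{(5.9) Lemma.}
$\sum_{F(p)\leq R}d(p)\leq CR^n$, with $C$ independent of $R$ and of the
minimiser.
\end{stat}

\begin{pf}
Test $\mathop{\rm div}J\geq0$ against $\max(1-F,0)$, cut off near $\Delta$. As $J$
is bounded and $\Delta$ has codimension two, the cut-off contributes nothing in
the limit. Thus $\int_{F<1}\pr{dF}J\geq0$. The vectors $m$ of non-negative level
have $|m|\leq CR$ and contribute at most $CR^{n+1}$ for $\ep\leq1/R$. Letting
$\ep\to0$ we find a generic $y$ with
$$\sum_mS^R_y(m)\,|\pr{dF}m|\leq CR^{n+1}\;.$$
So the vectors of level below $-R$ have total mass at most $CR^n$. The others
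satisfy $|m|\leq CR$, and have total mass at most $CR^n$ by (5.7).
\end{pf}

\begin{stat}{(5.10) Proposition.}
The functional $\cl_\infty$ has a minimiser. For it we have, uniformly at all
generic points and on both sides of all wall points:

{\rm(a)} $\sum_m\mu_y(p,m)\,|m|\leq C_p$ for every $p$;

{\rm(b)} $\sum_{|m|\leq CR}S^R_y(m)\geq cR^n$ for all large $R$.
\end{stat}

\begin{pf}
Let $w_k$ minimise $\cl_k$. After passing to a subsequence, $w_k\to w\in\cp$ and
the $\ell_{w_k}$ converge. By (5.9) we have
$0\leq\log w_k(p)-\ell_{w_k}(p)\leq C+n\log(1+F(p))$. So the limit of the
$\ell_{w_k}$ is $\ell_w$. These functions are uniformly Lipschitz near $Q$, and
therefore
$$\cl_\infty(w)\leq\liminf\cl_k(w_k)\leq\lim\cl_k(w')=\cl_\infty(w')$$
for every $w'\in\cp$.

For $0<\ep\leq1$ put $w_\ep=w_{y,\xi+\ep dF}$, with $\xi=\xi(y)$. By (4.2)(b) we
have $w_\ep\leq e^{\ep F}w$. So replacing $w$ by $w_\ep$ increases
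$\Lambda_\infty$, and any partial sum of $W$, by at most $C\ep$. By minimality,
neither $\Lambda_\infty$ nor a term of $W$ can decrease by more than $C\ep$.

For the term $p$ of $W$, divide by $\ep$ and let $\ep\to0$. We get a lower bound
for $\sum_m\mu_y(p,m)\pr{dF}m$, and (4.2)(b) gives (a).

For (b) take $\ep=1/R$. The difference $\ell_{w_\ep}-\ell$ is at most $C\ep$ on
$Q$ and has average at least $-C\ep$. So it is at least $-C\ep$ on half of $Q$.
It is uniformly Lipschitz near $Q$ by (5.2). Hence there are $cR^n$ integral
points $p$ with $F(p)\leq R$ and $\ell_{w_\ep}(p)-\ell(p)\geq-C$. For these
$$\sum_m\mu_y(p,m)e^{\pr{dF}m/R}=w_\ep(p)e^{-\ell(p)}\geq c\;.$$
Sum over $p$. By (5.7) and the support, the vectors with $|m|>CR$ contribute less
than half of the resulting lower bound if $C$ is large. This proves (b). Both
estimates pass to one-sided limits.
\end{pf}

We fix this minimiser. By (a), (\ref{straight}) and (\ref{conv}) each
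distribution $\pi$ has a finite mean $a\in\Gamma_H$. Applying this to finitely
many $p$ which span a chart, we see that $|\nu|\,|a|$ is locally bounded on
$B_0$. As $\Gamma_H$ is pointed, also $\sum\pi(v)|v|\leq C|a|$.

\begin{stat}{(5.11) Proposition.}
We have $\kappa=0$, and the measure $\sum_H|\nu|^2|a|\,\lambda_H$ is locally
finite on $B_0$.
\end{stat}

\begin{pf}
Take $\ep=1/R$ in (5.8). Then $|J|\leq CR^{n+1}$. By (5.10)(b) and (5.7), for
every covector $\nu$ a mass $cR^n$ lies on vectors with $|m|\leq CR$ and
$|\pr\nu m|\geq c|\nu|R$. Integrating (5.8) against a test function, we find that
$$R\mathop{\rm tr}\kappa+\sum_H|\nu|\min(1,|\nu|Rt)\,\lambda_H$$
is locally bounded, uniformly in $R$. So $\kappa=0$. For $R\to\infty$ we have
$Rt\to-\pr{dF}a\geq c_0|a|$, and Fatou's lemma gives the second statement.
\end{pf}

\section{The flat structure}

\para{(6.1) Parallel transport.}
Call a segment in a chart {\sl good\/} if its end points are generic, its other
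points are generic or wall points, the sum of $|\nu|\,|a|$ over its wall points
is finite, and $\xi$ is a pure jump function on it. By (5.11) and slicing
\cite[\S3.11]{AFP}, almost every pair of points in a chart spans a good segment.
A {\sl good path\/} is a finite chain of good segments. We fix a base point $y_*$
which is joined by good paths to almost all points, and put $V=T_{y_*}B$.

To the crossing of a wall point from the positive to the negative side we attach
the shear
$$m\longmapsto m+\pr\nu m\,a\;.$$
It fixes $H$ and has determinant $1$. Along a good path $\gamma$ from $y$ to $y'$
the ordered product of these shears converges absolutely. It defines a volume
preserving map $T_\gamma\colon T_yB\to T_{y'}B$.

\begin{stat}{(6.2) Lemma.}
For a sequence $R\to\infty$ let $\mu^R_y$ be a non-negative combination of the
$\mu_y(p,\,\cdot\,)$ with $F(p)\leq CR$. Suppose that its coefficients do not
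depend on $y$ and that its total mass is bounded. Then for every good path
$\gamma$ from $y$ to $y'$ and every compactly supported $C^1$-function $\eta$
$$\sum_m\mu^R_{y'}(m)\,\eta(m/R)-\sum_m\mu^R_y(m)\,\eta(T_\gamma m/R)
\longrightarrow0\;.$$
\end{stat}

\begin{pf}
Transport $\eta$ back along the path to functions $\eta_s$, and consider
$\sum_m\mu^R_{\gamma(s)}(m)\eta_s(m/R)$. This is a finite sum of pure jump
functions of $s$. So we only have to estimate its jumps.

Let $X_k$ be the sum of $k$ independent vectors with distribution $\pi$. By
(\ref{conv}) the jump at a wall point is a sum of terms
$$\pm\mu^R(m)\Bigl({\bf E}\,\eta_s\bigl((m+X_k)/R\bigr)-
\eta_s\bigl((m+ka)/R\bigr)\Bigr)\;,\qquad k=|\pr\nu m|\;,$$
where $\mu^R$ is taken on the side to which $m$ points, and $\eta_s$ on the other
side. Adding an element of $\Gamma_H$ does not raise the level. So by (4.2)(b)
only vectors with $|m|\leq CR$ contribute. The jump is therefore at most
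$$\frac CR\max_{k\leq C|\nu|R}{\bf E}\,|X_k-ka|\;.$$
This is at most $C|\nu|\,|a|$, and tends to zero by the law of large numbers.
Dominated convergence finishes the proof.
\end{pf}

\begin{stat}{(6.3) Lemma.}
{\rm(a)} The maps $T_\gamma$ and their inverses are uniformly bounded, for all
good paths starting at $y_*$.

{\rm(b)} For almost every $y$ and every good path $\gamma$ from $y$ to a point
$y'$, the vector $T_\gamma y$ is a limit of vectors $m/R$, where
$N_{p,m}(y')\neq0$ for points $p$ with $p/R\to y$. In particular
$$\pr{d\varphi(y')}{T_\gamma y}\leq\varphi(y)\qquad\hbox{for all }\varphi\in\cf\;.$$
\end{stat}

\begin{pf}
(a) Apply (6.2) to $R^{-n}S^R$, which has bounded mass by (5.9). Along a
subsequence the rescaled measures at $y_*$ converge vaguely to a finite measure
$S$ on $V$, with density at most $1$. At the other end of $\gamma$ they converge
to the image of $S$ under $T_\gamma$. By (5.10)(b) this image gives mass at least
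$c$ to a ball of fixed radius.

The preimage of that ball is thus an ellipsoid with $S$-mass at least $c$. As $S$
is finite and has bounded density, the ellipsoid meets a fixed ball of $V$ in a
set of volume at least $c/2$. So its shortest axis is bounded from below, and
$T_\gamma$ is bounded. The inverse is bounded because the volume is preserved.

(b) Let $p_R$ be an integral point nearest to $Ry$. By (5.9) the integral of
$d(p_R)$ over a compact set of points $y$ is bounded. By Fatou's lemma, for
almost every $y$ the number $d(p_R)$ is bounded along a subsequence. As $\ell$ is
locally Lipschitz and $\ell(Ry)=\pr{\xi(y)}{Ry}$, we have
$$\mu_y(p_R,p_R)=e^{\pr{\xi(y)}{p_R}-\ell(p_R)}\geq c\;.$$
Apply (6.2) to $\mu(p_R,\,\cdot\,)$. It shows that at $y'$ there is positive mass
on vectors $m$ with $m/R$ arbitrarily close to $T_\gamma y$. The inequality
follows from (4.2)(b).
\end{pf}

\begin{stat}{(6.4) Theorem.}
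There are a finite group $G\subset GL(V)$ and a homogeneous bi-Lipschitz
homeomorphism $\dev\colon B\to V/G$, under which every function in $\cf$
corresponds to a $G$-invariant convex function on $V$. Moreover $(S_n)$ holds.
\end{stat}

\begin{pf}
Let $G$ be the closure of the group of the $T_\gamma$, for good loops $\gamma$ at
$y_*$. It is compact by (6.3)(a). We give $V$ an invariant inner product. For a
good path $\gamma$ from $y_*$ to $y$, let $\dev(y)\in V/G$ be the class of
$T_\gamma^{-1}y$. It does not depend on $\gamma$, and it is homogeneous in $y$.

Let $y(s)$ run through a good segment, with transport $T_s$ from $y_*$. The shear
at a wall point fixes that point. So $T_s^{-1}y(s)$ has no jumps, and is
absolutely continuous with derivative $T_s^{-1}\dot y$. By (6.3)(a), $\dev$ is
Lipschitz on almost all pairs in a chart, with a uniform constant. It extends to
each closed maximal cone. The extensions agree on the facets, and so by (1.5)
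everywhere. We get a Lipschitz map on $B$.

For $\varphi\in\cf$ and $m\in V$ put
$$\tilde\varphi(m)=\sup_\gamma\pr{d\varphi(y')}{T_\gamma m}\;,$$
where $\gamma$ runs over all good paths from $y_*$, and $y'$ is the end point.
This is a $G$-invariant convex Lipschitz function. By (6.3)(b) we have
$\tilde\varphi(\dev y)\leq\varphi(y)$ for almost every $y$. A path ending in $y$
gives equality, by Euler's relation. So
$$\tilde\varphi\circ\dev=\varphi\quad\hbox{on }B\;.$$
The coordinates $y_j$ are linear combinations of the $F_A$. Hence $\dev$ has a
Lipschitz left inverse, and is a closed bi-Lipschitz embedding. If $G$ were
infinite, $V/G$ would have dimension less than $n$. So $G$ is finite.

The free orbits form a connected $n$-manifold, which is dense in $V/G$. The
closed set $\dev(\Delta)$ has Hausdorff dimension at most $n-2$ and does not
disconnect it. In the complement of this set the image of $B$ is non-empty and
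closed. It is open by invariance of domain. So $\dev$ is surjective.

The vectors $T_\gamma^{-1}y$, with $y$ as in (6.3)(b), are therefore dense in
$V$. By (6.3)(b), applied to the reversed paths, the exponents at $y_*$ have
dense directions. This proves $(S_n)$.
\end{pf}

The induction is now complete.

\para{(6.5) Proof of Theorem (1.2).}
The case $n=1$ is clear. If $D$ is reduced and $K_X+D\sim0$, the theorem follows
from (6.4). Otherwise $2(K_X+D)\sim0$ by \cite[Cor.~3]{FMM}. Let
$(\tilde X,\tilde D)$ be the index one cover. It has reduced boundary, and an
involution $\iota$ with $\iota^*\Omega=-\Omega$. The cone over $\cd(X,D)$ is
$\tilde B/\iota$.

Let $\iota$ act on $\P^1$ by $z\mapsto1/z$. The form $\Omega\wedge d\log z$ makes
$(\tilde X\times\P^1)/\iota$ a pair of the kind (1.5), with skeleton
$(\tilde B\times\R)/\iota$. The function $g=z+1/z$ is regular on the interior of
a good model, and $\max(F_g,0)\in\cf$ is the absolute value of the last
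coordinate. Its zero set is $\tilde B/\iota$. By (6.4) this set is homeomorphic
to ${\cal K}/G$, for a closed convex $G$-invariant cone ${\cal K}$ of dimension
$n$.

If ${\cal K}$ is a linear space, we are done. Otherwise it is the orthogonal sum
of a linear space and a pointed cone. The latter has a $G$-fixed ray in its
relative interior. Stretching away from this ray identifies ${\cal K}$
equivariantly and homogeneously with a half space in its linear span. So
${\cal K}/G\cong\R^n/(G\times\Z/2)$, where $\Z/2$ is generated by the reflection
in the boundary of the half space. \hfill$\square$

\para{(6.6) Proof of Theorem (1.3).}
The variety $X$ is rationally connected \cite[\S2]{KX}, hence simply connected,
and $K_X+D\sim0$. We may assume that $n\geq3$. By \cite[Thm.~2]{KX} the dual
complex is simply connected. The same holds for the links of dimension at least
two, which are dual complexes of strata. By induction and van Kampen's theorem,
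the complement $B^\circ$ of the cones of codimension at least three is a simply
connected manifold. In particular $G$ contains no reflection.

Let $G'\subset G$ be generated by the rotations, that is, the elements with fixed
space of codimension two. Remove from $V$ the fixed spaces of higher codimension
and the preimage of $B\setminus B^\circ$. The remaining set $V'$ is connected.
The quotient $V'/G$ is the complement in $B^\circ$ of a closed set of Hausdorff
dimension at most $n-3$, so it is simply connected. But $V'/G'\to V'/G$ is a
connected covering with group $G/G'$. Hence $G$ is generated by rotations. For
such a group $V/G$ is a piecewise linear manifold, by the theorem of Mikhailova
and Lange \cite{La}. Its link $S^{n-1}/G$ at the origin is a sphere.
\hfill$\square$

\para{(6.7) Proof of Corollary (1.4).}
All minimal strata of $X_0$ have the same dimension \cite[4.40]{Ko}, so they are
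points. By adjunction each component is a log Calabi--Yau pair with maximal
intersection and standard coefficients. In the semistable case it is an snc pair.
The open star of the corresponding vertex is the cone over its dual complex. Now
apply (1.2) and (1.3). \hfill$\square$

\end{document}
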